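\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{introTheorem}{Theorem}
\renewcommand{\theintroTheorem}{\Alph{introTheorem}}
\newtheorem{introProp}[introTheorem]{Proposition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\mot}{mot}
\DeclareMathOperator{\red}{red}

\title[Strong Monodromy Conjecture over a plane curve]{The Strong Monodromy Conjecture for homogeneous polynomials fibered over an arbitrary plane curve}
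\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the motivic Strong Monodromy Conjecture for all homogeneous, possibly non-reduced, polynomials in $n\geq 3$ variables whose divisor contains the branch loci of successive linear projections down to $\PP^2$. Nothing is assumed about the resulting plane curve. The case $n=3$ removes the quasi-homogeneity hypothesis from a theorem of Bath and Veys. The poles at issue need not be visible on the log canonical modification. We show that a minimal model of the cone over the plane curve either supplies a nonzero period, and with it a Bernstein--Sato root, or leads to a model on which the candidate pole does not occur.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\in\CC[x_1,\dots,x_n]$ be nonconstant. Two finite sets of negative rational numbers measure its singularities. The first consists of the roots of the Bernstein--Sato polynomial $b_f(s)$, which is defined by differential operators. The second consists of the poles of the motivic zeta function $Z_f^{\mot}(s)$ of Denef and Loeser \cite{DL}, which is defined by arcs. The Strong Monodromy Conjecture predicts that the second set lies in the first. Its local version at $0$ compares $Z^{\mot}_{f,0}(s)$ with $b_{f,0}(s)$.

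The conjecture is known for $n=2$ \cite{Loe}, for semi-quasi-homogeneous singularities \cite{BBV}, and for hyperplane arrangements \cite{DY,Wu}. For arbitrary $f$ it is known for poles of order at least $n-1$ \cite{NX,Es}. Budur, Shi and Zuo \cite{BSZ} showed that every boundary divisor of the log canonical modification gives a root.

For homogeneous $f$ in three variables, the weaker conjecture about monodromy eigenvalues was proved for the topological zeta function in \cite{ACLM}. Bath and Veys \cite{BV} proved the strong motivic conjecture when the reduced plane curve has only quasi-homogeneous singularities; see also \cite{Sa}. We allow any plane curve, and any number of further variables in the following sense.

\begin{define}\label{def-fibered}
A homogeneous $f\in\CC[x_1,\dots,x_n]$, $n\geq3$, is \emph{fibered over a plane curve} if $f=f_3f_4\cdots f_n$, with $f_k\in\CC[x_1,\dots,x_k]$ homogeneous and nonconstant, and if for $4\leq k\leq n$:
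\begin{enumerate}[label=(\roman*)]
\item $f_k$ is monic in $x_k$;
\item the discriminant $\Delta_k$ of $(f_k)_{\red}$ with respect to $x_k$ divides a power of $f_{k-1}$.
\end{enumerate}
We write $g=f_3$, $d_j=\deg(f_3\cdots f_j)$ and $d=d_n$.
\end{define}

\begin{introTheorem}\label{thmA}
Let $n\geq3$ and let $f\in\CC[x_1,\dots,x_n]$ be homogeneous and fibered over a plane curve. Then the Strong Monodromy Conjecture holds for $f$, both globally and locally at $0$.
\end{introTheorem}

For $n=3$ the hypothesis is empty. For $n=4$ the divisor is an arbitrary surface in $\PP^3$ together with any cone that has its vertex off the surface and contains the branch locus of the projection from that vertex. In general one may start from any form $f_n$ and, in general coordinates, take $f_{k-1}=\Delta_k$ (or $x_{k-1}$, should $\Delta_k$ be constant). The singularities need not be isolated or quasi-homogeneous.

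\begin{convention}
Polynomials may be non-reduced. Definition \ref{def-fibered} depends only on the zero set, so all multiplicities in Theorem \ref{thmA} are arbitrary.
\end{convention}

One would like the conjecture for all homogeneous polynomials, that is, for $f_n$ without its discriminants. We do not obtain this when $n\geq4$; see Remark \ref{rmk-limit}.

\medskip

Our strategy is to compute no residues. For each number that is not a root, we look for a model on which it is not even a candidate pole. The models we allow are those of \emph{strict toric type} (Definition \ref{def-toric}). The next criterion is a variant of results in \cite{Ve,BN,LMVV}.

\begin{introProp}\label{propB}
Let $f\in\CC[x_1,\dots,x_n]\setminus\CC$ and $s_0\in\QQ$. Suppose that $f$ has a model $(Y,B)$ of strict toric type with $\nu_E+N_Es_0\neq0$ for every component $E$ of $B$. Then $s_0$ is a pole of neither $Z_f^{\mot}(s)$ nor $Z_{f,0}^{\mot}(s)$.
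\end{introProp}

For $f$ as in Theorem \ref{thmA} there is an evident model, and \cite{BSZ} accounts for all its candidate poles except the numbers $-j/d_j$. The divisors responsible for these need not appear on the log canonical modification, and that modification need not be of toric type. We treat them in three steps.
\begin{enumerate}[label=\emph{Step} \arabic*.]
\item Show that nonzero periods over suitable non-compact cycles give roots.
\item Describe a minimal model of the cone $\{g=0\}\subset\CC^3$, and find the obstructions to removing or moving its divisor over the origin.
\item Turn each obstruction into a nonzero period in $n$ variables.
\end{enumerate}

Step 1 works for every homogeneous polynomial. A cycle is \emph{admissible} if the integrand, measured in the log canonical bundle, tends to zero at its ends (Definition \ref{def-adm}).

\begin{introTheorem}\label{thmC}
Let $f\in\CC[x_1,\dots,x_n]$ be homogeneous of degree $d>0$. If $\int_cf^{-n/d}dx\neq0$ for some admissible cycle $c$, then $b_f(-n/d)=0$.
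\end{introTheorem}

Deducing roots from periods is the method of Loeser \cite{Loe}, who used the non-vanishing theorem of Deligne and Mostow \cite{DM}. As in \cite{BSZ}, our substitute for that theorem is logarithmic Akizuki--Nakano vanishing.

Step 2 finds three obstructions: a smoothing of a Du Val singularity, an exceptional surface of log general type, and an affine line in that surface which ends at a corner of its boundary. In their absence the exceptional surface is either contracted or carries a $\CC^*$-action that rescales the relevant volume forms. This action need not be linear, and it plays the part of the non-traceless derivations of \cite{BV}. Step 3 then gives the following.

\begin{introTheorem}\label{thmD}
Let $f$ be fibered over a plane curve, and let $s_0\in\QQ$ with $b_f(s_0)\neq0$. Then $f$ has a model $(Y,B)$ of strict toric type with $\nu_E+N_Es_0\neq0$ for every component $E$ of $B$.
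\end{introTheorem}

Theorem \ref{thmA} is the combination of Proposition \ref{propB} and Theorem \ref{thmD}.

\medskip

Section \ref{sec-models} proves Proposition \ref{propB} and constructs models for fibered polynomials. Section \ref{sec-periods} proves Theorem \ref{thmC}. Section \ref{sec-cones} carries out Step 2, and Section \ref{sec-proof} proves Theorems \ref{thmD} and \ref{thmA}.

\section{Motivic zeta functions and models of toric type}\label{sec-models}

\subsection{Models and Bernstein--Sato polynomials}

Let $f$ be a regular function on a smooth variety $X$. A \emph{model} of $f$ is a proper birational morphism $Y\to X$, with $Y$ normal, that is an isomorphism over $\{f\neq0\}$. Its boundary $B$ is the reduced preimage of $\{f=0\}$. For a component $E$ of $B$ we put $N_E=\ord_Ef$ and $\nu_E=1+\ord_EK_{Y/X}$. We use the terminology of \cite{KM}.

The \emph{log canonical modification} is the unique model with $(Y,B)$ log canonical and $K_Y+B$ ample over $X$. It exists by \cite{OX}. Suppose that a projective model is log canonical and that $K_Y+B$ is only nef over $X$. Then it maps crepantly onto the log canonical modification, by the base point free theorem for the klt pair $(Y,B-\epsilon\Div f)$.

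Recall that $b_f(s)$ is the monic polynomial of least degree for which
\begin{equation}\label{eq-functional}
b_f(s)f^s=P(s)f^{s+1}
\end{equation}
for some differential operator $P(s)$. Every local polynomial $b_{f,p}(s)$ divides $b_f(s)$ and is unchanged when $f$ is multiplied by a unit. For homogeneous $f$ we have $b_{f,0}(s)=b_f(s)$.

\begin{theorem}[{\cite[Theorem 1.3]{BSZ}}]\label{thm-BSZ}
If $E$ is a boundary component of the log canonical modification of $f$, then $b_f(-\nu_E/N_E)=0$.
\end{theorem}

\subsection{Pairs of toric type}

\begin{define}\label{def-toric}
A normal variety $Y$ with a reduced divisor $B$ is of \emph{toric type} if, analytically near each point, it is the germ at the origin of
\[
(T\times\CC^r,\ \partial T\times\CC^r)/G .
\]
Here $T$ is an affine toric variety with a fixed point, $\partial T$ is its toric boundary, and $G$ is a finite subgroup of the torus of $T$ that acts diagonally on $\CC^r$. The pair is of \emph{strict} toric type if in addition every component of $B$ is unibranch.
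\end{define}

Such a pair is log canonical and smooth off $B$. Put $\mathcal M=K_0(\mathrm{Var}_{\CC})[\LL^{-1}]$. We will show that the zeta functions in Proposition \ref{propB} lie in $\mathcal M[\LL^{-s}]$ localized at $\LL-1$ and at the elements $1-\LL^{-\nu_E-N_Es}$. This excludes a pole at $s_0$ in the sense of \cite{RV}, which is the sense used in \cite{BV}.

\begin{proof}[Proof of Proposition \ref{propB}]
Zeta functions are additive over constructible partitions of $Y$, so we may work in a Zariski neighborhood of a point of $Y$.

Let $y_1,\dots,y_r$ be the coordinates of $\CC^r$ in a chart. Every character of $G$ extends to the torus of $T$. So $y_j$, divided by a suitable monomial, is a section of $\cO_Y(D_j)$ for a Weil divisor $D_j$ supported on $B$. By strictness $D_j$ is algebraic. Algebraic sections generate the analytic stalk, so we may choose the $y_j$ to be given by algebraic sections. Adding the divisors $\{y_j=0\}$ to $B$ then gives a toroidal embedding without self-intersection. The added divisors have $(N,\nu)=(0,1)$.

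The functions $N$ and $\nu$ are linear on the cone $\sigma_O$ of each stratum $O$. A regular subdivision gives an embedded resolution whose strata are split torus bundles over the $O$. Hence the formula of \cite{DL} for arcs centered in a constructible set $\Sigma\subset Y$ becomes
\[
\LL^{-n}\sum_O[O\cap\Sigma]\,(\LL-1)^{\dim\sigma_O}\sum_{v}\LL^{-\nu(v)-N(v)s},
\]
where $v$ runs over the interior lattice points of $\sigma_O$. Triangulating $\sigma_O$ without adding rays shows that the inner sum has only the stated denominators.
\end{proof}

\subsection{Adding one variable}

The next construction is the stable model of a line with marked points, as used for instance in \cite{dJ}. It works equally well for analytic spaces.

\begin{lemma}\label{lem-step}
Let $(Y,B)$ be of toric type. Let $h\in\cO(Y)[z]$ be monic and nonconstant, with discriminant invertible off $B$ and roots $\phi_i$. There is a projective birational morphism $Y^+\to Y\times\CC$, which is an isomorphism off $(B\times\CC)\cup\{h=0\}$, such that the reduced preimage $B^+$ of this set has the following properties.
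\begin{enumerate}[label=(\alph*)]
\item The pair $(Y^+,B^+)$ is of toric type, and it is strict if $(Y,B)$ is. If $(Y,B)$ is locally a product over a smooth parameter space, then so is $(Y^+,B^+)$.
\item The relative log canonical divisor of $(Y^+,B^+)$ over $(Y,B)$ is ample over $Y\times\CC$. On a finite cover it is generated by the forms $dz/(z-\phi_i)$, so it is semiample.
\item Apart from the components of $\{h=0\}$, each component of $B^+$ dominates a component $E$ of $B$. At such a component $z$ is a generic point of a disc for the valuation $\ord_E$, namely the unit disc or the smallest disc containing two given roots. All these discs occur.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tilde Y$ be the normalization of $Y$ in the splitting field of $h$. Take the normalized blow-up of $\tilde Y\times\CC$ along the fractional ideal generated by the $1/(z-\phi_i)$, and let $Y^+$ be its quotient by the Galois group. We describe $Y^+$ over a chart.

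After passing to a toric cover of $T$ and enlarging $G$, the roots are single-valued. Then $\phi_i-\phi_j$ is a unit times a monomial $m_{ij}$. For each toric valuation, the minimum of the values of $m_{ij},m_{jk},m_{ik}$ is attained twice. So two of these monomials are equal, and they divide the third.

The roots therefore form a tree of clusters $J$, each with a monomial radius $m_J$ and a barycenter $\phi_J$. Consider the associated family of nodal curves. Its central fiber consists of the original line $\CC$, of radius $1$, and one $\PP^1$ with coordinate $(z-\phi_J)/m_J$ for each cluster. There are three kinds of points.
\begin{itemize}
\item At a smooth unmarked point, a coordinate is added to $\CC^r$.
\item At a point of the section $z=\phi_i$, the variety $T$ is replaced by $T\times\CC$.
\item At the node joining $J$ to the next larger disc $J'$, the variety $T$ is replaced by the toric variety $\{ab=m_J/m_{J'}\}\subset T\times\CC^2$. Here $a=(z-\phi_J)/m_{J'}$ and $b=m_J/(z-\phi_J)$.
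\end{itemize}
In each case the stabilizer of the point in $G$ acts on the new coordinates by characters.

The form $dz/(z-\phi_i)$ generates the relative log dualizing sheaf on the chain of components joining $\phi_i$ to the original line. So these forms generate it everywhere. It has positive degree on each compact component, since such a component has at least three special points. Hence this family is the normalized blow-up above, and (b) holds.

Parts (a) and (c) can be read off from the charts. For strictness, note that two branches through one point which lie over the same $E$ belong to discs of different radii.
\end{proof}

Now let $f$ be fibered over a plane curve, and let $Y\to\CC^3$ be a model of $g$ of toric type. Applying Lemma \ref{lem-step} to $(f_4)_{\red},\dots,(f_n)_{\red}$ in turn gives a model $\widehat Y\to\CC^n$ of $f$, again of toric type. By (b), if $K_Y+B$ is nef or ample over $\CC^3$, then the same holds on $\widehat Y$ over $\CC^n$.

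Let $C\subset\PP^2$ be the curve $\{g=0\}$. For a modification $S\to\PP^2$ that is an isomorphism off $C$, let $B_S$ be the reduced preimage of $C$. Let $Y_S$ be the total space of the pull-back of $\cO(-1)$. It is a model of $g$, and we call its zero section $F$.

\begin{lemma}\label{lem-S}
Suppose that $b_f(s_0)\neq0$. We can choose $S$ projective, such that $(S,B_S)$ is of strict toric type, $K_S+B_S$ is nef over $\PP^2$, and $\nu_E+N_Es_0\neq0$ for every boundary component $E$ of $\widehat{Y}_S$ not lying over $F$.
\end{lemma}

\begin{proof}
Start with the log canonical modification $S$ of $(\PP^2,C)$. It is obtained from the minimal normal crossing resolution by contracting the chains of exceptional curves that meet the rest of the divisor at most twice \cite{Ve}. So it is of toric type. Over $(\CC^3\setminus0)\times\CC^{n-3}$, the model $\widehat Y_S$ is the log canonical modification of $f$. The last assertion therefore holds by Theorem \ref{thm-BSZ}.

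Strictness fails only at nodes of irreducible components of $C$. Blow up each of these with weights $(p,q)$; this is crepant. By Lemma \ref{lem-step}, a new component of $\widehat Y_S$ is given by a choice of disc at each level. These choices single out a stratum of codimension two in the old model, whose cone is the cone of the node. The new component is the monomial valuation with weights $(p,q)$ at this stratum.

Thus its value of $\nu+Ns_0$ is a positive multiple of $p\alpha'+q\alpha''$, where $(\alpha',\alpha'')$ belongs to a finite list of pairs of nonzero numbers. Take $p/q$ general.
\end{proof}

\section{Concerning periods and Bernstein--Sato roots}\label{sec-periods}

\subsection{Admissible cycles}

Let $V$ be a smooth variety of dimension $m$. Let $\omega=\varphi\eta$, where $\eta$ is an algebraic $m$-form without zeros and $\varphi$ is a rational power of a unit. Fix an open embedding $V\subset Z$ such that $B_Z=Z\setminus V$ is a divisor and $(Z,B_Z)$ is log canonical. A continuous metric on $K_Z+B_Z$ defines a function $\|\omega\|$ on $V$. Over compact subsets of $Z$ it is unique up to a bounded factor. When $V=\{f\neq0\}\subset\CC^m$, we take for $Z$ the log canonical modification.

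All chains are subanalytic, locally finite in $V$ and relatively compact in $Z$. Each simplex carries a branch of $\varphi$.

\begin{define}\label{def-adm}
A chain is \emph{admissible} if $\|\omega\|\to0$ along its support as one approaches $B_Z$.
\end{define}

Let $\mu:W\to Z$ be the functorial log resolution \cite{Ko}, with boundary $B=\sum B_i$. For a $\QQ$-Cartier divisor $A$ supported on $B_Z$, put
\[
\beta_i=\ord_{B_i}\mu^*A+\ord_{B_i}\varphi,\qquad B_+=\bigcup_{\beta_i>0}B_i,\qquad B_-=\bigcup_{\beta_i\leq0}B_i .
\]
Let $H_k(A,\varphi)$ be the homology of the complex of chains whose closure in $W$ misses $B_-$. For $A=A_\eta:=\Div\eta+B_Z$, the norm $\|\omega\|$ is locally comparable to $\prod|z_i|^{\beta_i}$, where $z_i$ is an equation of $B_i$. In this case all these chains are admissible.

\begin{remark}\label{rmk-adm}\,
\begin{enumerate}[label=(\alph*)]
\item On an admissible chain, \L ojasiewicz's inequality bounds $\|\omega\|$ by a positive power of the distance $r$ to $B$. In the coordinates $\log z_i$, the volume of a subanalytic chain grows at most like a power of $|\log r|$. So for $q$ regular on $Z$ the integral of $q\omega$ converges, and Stokes' theorem holds without a contribution from $B$.
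\item Increasing $|z_i|$ for $B_i\subset B_-$ does not increase $\prod|z_i|^{\beta_i}$. So an admissible cycle can be pushed off $B_-$ through admissible cycles. This gives a class in $H_m(A_\eta,\varphi)$ with the same periods.
\item Suppose that $V=\{f\ne0\}\subset\CC^m$ with $f$ homogeneous, and that $\omega$ is homogeneous of degree $0$. Then $\int_cq\omega=q(0)\int_c\omega$ for every polynomial $q$ and every admissible cycle $c$. Indeed, rotation by $e^{i\theta}$ is an isotopy of admissible cycles, and for homogeneous $q$ it multiplies the integral by $e^{i\theta\deg q}$.
\end{enumerate}
\end{remark}

\begin{lemma}\label{lem-vanishing}
Suppose that $Z$ is projective and $A$ is ample. Then $H_k(A,\varphi)=0$ for $k<m$. If $A=A_\eta$, there is an admissible cycle $c$ with $\int_c\omega\neq0$.
\end{lemma}

\begin{proof}
Consider the complex $\varphi\cdot\Omega_W^\bullet(\log B)(-\lceil\mu^*A\rceil)$. Its exponent along $B_i$ lies in $[\beta_i,\beta_i+1)$. So it is positive along $B_+$ and is not a positive integer along $B_-$. By the logarithmic comparison theorem \cite{EV}, its hypercohomology is that of the local system, extended by zero across $B_+$ and by the full direct image across $B_-$. Integration therefore makes it dual to $H_\bullet(A,\varphi)$.

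By \cite{AMPW}, if $A'$ is an ample $\QQ$-divisor on $W$ supported on $B$, then
\[
H^q\big(W,\Omega^p_W(\log B)(-\lceil A'\rceil)\big)=0\qquad\text{for }p+q<m.
\]
As $\mu$ is a sequence of blow-ups over $B_Z$, there is an effective divisor $D$ supported on $B$ such that $A'=\mu^*A-\epsilon D$ is ample for small $\epsilon>0$. Moreover $\lceil A'\rceil=\lceil\mu^*A\rceil$. So the hypercohomology vanishes in degrees below $m$, and global $m$-forms inject into it in degree $m$. For $A=A_\eta$, log canonicity says that $\omega$ is such a global form.
\end{proof}

The proof applies to any log resolution obtained by blow-ups over $B_Z$.

\subsection{Deforming the exponent}

Let $f\in\CC[x_1,\dots,x_m]$ be nonconstant and $V=\{f\neq0\}$. Let $\eta$ be a polynomial $m$-form without zeros on $V$, and let $\omega=f^{s_0}\eta$ with $s_0\in\QQ$. Define $W$ and $B_\pm$ using $A_\eta$. Fix $e\geq1$, and put
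\[
\chi=1+\sum_k a_kx_k^e,\qquad H=\{\chi=0\},
\]
with general constants $a_k$. Let $R=\CC\{s-s_0\}$.

\begin{proposition}\label{prop-deform}
Let $c$ be an admissible $m$-cycle. There is a chain $c_s$ with coefficients in $R\cdot f^s$, with closure missing $B_-$ and boundary in $H$, whose value at $s_0$ is homologous to $c$ relative to $H$. Over the fraction field of $R$, it is homologous to a compact chain in $V$ with boundary in $H$. For every polynomial $q$, the function $\int_{c_s}qf^s\eta$ is holomorphic at $s_0$, with value $\int_cq\omega$.
\end{proposition}

\begin{proof}
Let $\bar Z$ be the log canonical modification of $(\PP^m,\PP^m\setminus V)$, and let $H_\infty$ be the hyperplane at infinity. By Bertini's theorem, $\bar H$ is transversal to the boundary of the resolution of $\bar Z$. For $M\gg M'\gg0$ the divisor
\[
A=A_\eta+M\bar H-M'H_\infty
\]
is ample on $\bar Z$. The corresponding $\beta_i$ are positive along $\bar H$, negative over $H_\infty$, and unchanged elsewhere.

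Apply Lemma \ref{lem-vanishing} to $V\setminus H$. It shows that the complex of chains missing $B_-$, taken relative to $H$, has no homology in degree $m-1$ at $s=s_0$. With coefficients in $R\cdot f^s$ this is a perfect complex over the discrete valuation ring $R$. By Nakayama's lemma its homology in degree $m-1$ vanishes too. So every class of degree $m$ at $s_0$ lifts.

The function $f$ vanishes on every component of $B_+$. Over the fraction field the monodromy around these components is therefore nontrivial, and the local homology along $B_+$ vanishes. This gives the compact representative. Finally, the integral over $c_s$ converges uniformly for $s$ near $s_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Take $s_0=-n/d$ and $\eta=dx$. Multiply \eqref{eq-functional} by $\chi^M$, where $M$ exceeds the order of $P$. Integrate by parts over the compact representative of $c_s$. The boundary terms vanish on $H$, so
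\begin{equation}\label{eq-parts}
b_f(s)\int_{c_s}\chi^Mf^s\,dx=\int_{c_s}P^*(\chi^M)f\cdot f^{s}\,dx,
\end{equation}
where $P^*$ is the adjoint operator. Let $s\to s_0$. By Remark \ref{rmk-adm}(c) we get $b_f(s_0)\int_cf^{s_0}dx=0$.
\end{proof}

\section{Minimal models of cones over projective plane curves}\label{sec-cones}

In this section $g\in\CC[x_1,x_2,x_3]$ is any nonconstant form. Take $S$ projective, with $(S,B_S)$ of strict toric type and $K_S+B_S$ nef over $\PP^2$. Run the minimal model program for $Y_S$, with its boundary, over $\CC^3$. Subtracting $\epsilon\Div g$ makes it a program for a $\QQ$-factorial klt threefold pair, so it terminates.

Call the result $(Y,B)$. It is a $\QQ$-factorial log canonical model of $g$ with $K_Y+B$ nef over $\CC^3$. The homotheties of $\CC^3$ act on it. It agrees with $Y_S$ over $\CC^3\setminus0$, so $F$ is the only divisor that can have been contracted.

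\subsection{Du Val points}

\begin{define}
A point of $Y$ is a \emph{Du Val point} if its germ has a finite cover $X$, \'etale off $B$, on which the reduced preimage of $B$ is a Cartier divisor $\{t=0\}$ with a Du Val singularity.
\end{define}

\begin{proposition}\label{prop-local}
The pair $(Y,B)$ is of strict toric type outside finitely many Du Val points.
\end{proposition}

\begin{proof}
The program is an isomorphism at the generic point of each log canonical center of $(Y,B)$. So a center of codimension $k$ lies on exactly $k$ components of $B$. At its generic point the pair is simplicial toric, with $B$ the full toric boundary.

Let $p$ lie on exactly $k\geq1$ components. They generate a finite subgroup of the local class group. Let $X$ be the corresponding abelian cover. It is \'etale in codimension one, hence \'etale off $B$. On $X$ the components become reduced Cartier divisors $\{t_i=0\}$. The germ $X$ is klt, and it is Gorenstein because $\Div(dx)$ is supported on $B$.

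The scheme $X_0=\{t_1=\dots=t_k=0\}$ is supported on a union of log canonical centers. By the first paragraph these have codimension $k$ and are minimal. There is a unique minimal center through a point, and it is normal with rational singularities \cite{Ka97,Ka98}. Moreover $X_0$ is Cohen--Macaulay. It is generically reduced, because the class group of a toric singularity is generated by its boundary divisors.

So $X_0$ is a rational Gorenstein germ of dimension $3-k$. If it is singular, then $k=1$ and $p$ is a Du Val point. If it is smooth, then $X$ is smooth and the $t_i$ are part of a coordinate system, which gives the required chart. Du Val singularities are isolated, so only finitely many points are exceptions.
\end{proof}

\subsection{The exceptional surface}\label{sub-surface}

For the rest of this section, assume that $(Y,B)$ is of strict toric type and that $F$ has not been contracted.

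The homotheties fix $F$ pointwise. In a chart at a point of $F$ they rescale the equation of $F$ and fix the other coordinates. Hence the points attracted to $F$ form an open set $\cU\subset Y$, which is a Seifert line bundle over $F$.

Let $B_F=F\cap(B-F)$ and $F^\circ=F\setminus B_F$. Then $F^\circ$ is the orbit space of $\cU\setminus B$, so it is an open subset of $\PP^2\setminus C$. In particular it is smooth and contains no complete curve. A \emph{corner} is a point where two components of $B_F$ meet.

By adjunction $K_F+B_F=(K_Y+B)|_F$ is nef, hence semiample \cite{Fu}. Let $\psi:F\to\Gamma$ be the contraction it defines.

\begin{define}
Suppose that $\dim\Gamma\leq1$. A component of $B_F$ is \emph{active} if it meets a fiber of $\psi$ that meets $F^\circ$. A \emph{critical curve} is an irreducible curve $\Lambda$ in a fiber of $\psi$, such that $\Lambda\cap F^\circ\cong\CC$ and the remaining point of $\Lambda$ is a corner.
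\end{define}

By a \emph{volume form} we mean a root of an algebraic pluricanonical form without zeros. Its \emph{logarithmic order} along a divisor is its order plus one. If $\CC^*$ acts on the variety, every unit and every volume form is semi-invariant, and so has a weight.

\begin{proposition}\label{prop-action}
Suppose that $\dim\Gamma\leq1$ and that there is no critical curve. Consider a nonempty finite set of volume forms on $F^\circ$, each with nonzero logarithmic order along every active component. Then there is a $\CC^*$-action on $(F,B_F)$ for which all of them have nonzero weight.
\end{proposition}

\begin{proof}
We begin with an observation. Let $(\tilde F,\tilde B)\to(F,B_F)$ be a toric modification at the corners, smooth above them. Let $\Lambda\not\subset\tilde B$ be a curve in a fiber of $\psi$, with $\Lambda^2<0$ and meeting $\tilde B$ only above corners. Then
\[
K_{\tilde F}\cdot\Lambda=-\tilde B\cdot\Lambda<0.
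\]
So $\Lambda$ is a $(-1)$-curve with $\tilde B\cdot\Lambda=1$, and its image is critical. By hypothesis, no such $\Lambda$ exists.

Let $\omega$ be one of the given forms. Near a fiber of $\psi$, let $\Omega$ be a root of a generator of a multiple of $K_F+B_F$, and put $\phi=\omega/\Omega$. Then $\phi$ has nonzero order along every active component.

\smallskip
\emph{Case 1: $\Gamma$ is a curve.} A general fiber of $F^\circ\to\Gamma$ is $\CC^*$. The logarithmic orders of $\omega$ at its two ends are $a$ and $-a$, with $a\neq0$. So the ends lie on two different sections. Choose a rational function $w$ that is a coordinate on the general fiber $\CC^*$. Every given form has nonzero weight under the vertical vector field $\zeta=w\partial_w$. It suffices to show that $\zeta$ is regular and tangent to $B_F$ in codimension one. This is clear along horizontal divisors.

Let $\theta$ be a local parameter on $\Gamma$. Up to a unit on $\Gamma$,
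\[
\Omega=\theta^b\,d\log\theta\wedge d\log w,
\]
and $b\geq0$ by log canonicity. Contracting with $\zeta$ gives $-\theta^b\,d\log\theta$. Hence $\zeta$ is logarithmic along the components of the fiber that lie in $B_F$. It can have a pole along another component $\Lambda$ only if $b=0$.

Suppose this happens. Then $d\log\theta\wedge d\log\phi$ is a unit multiple of $\Omega$, so it is regular along $\Lambda$. Taking the residue shows that $\phi$ is constant on $\Lambda$. All components of $B_F$ that meet $\Lambda$ are active, so $\Lambda$ meets $B_F$ only at corners. After blowing up these corners, $\Lambda$ is a component of a reducible fiber, so $\Lambda^2<0$. This contradicts the observation.

\smallskip
\emph{Case 2: $\Gamma$ is a point.} All components are active. Choose $\tilde F$ so that a power of $\phi$ is a morphism $\tilde F\to\PP^1$. Its fibers over $\CC^*$ meet $\tilde B$, and they do so only in toric exceptional curves on which $\phi$ is a nonconstant monomial. So the Stein factorization is \'etale over $\CC^*$, and its general fiber is a $\PP^1$ meeting $\tilde B$ twice. By the observation, its fibers over $\CC^*$ are irreducible.

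Thus $F^\circ$ is the complement of an \'etale bisection in a $\PP^1$-bundle over $\CC^*$. In other words, it is the quotient of a two-dimensional torus by a free action of a group of order at most two. On this torus $\Omega$ is the invariant form. Each given form is $\Omega$ times a nonzero power of a nontrivial character, and this character is fixed by the linear part of the group. A general cocharacter fixed by the linear part pairs nontrivially with all these characters. It acts on $F^\circ$.

The form $\Omega$ has a pole along every component of $B_F$, so these components come from toric valuations. Hence the vector field of the action is logarithmic along them, and the action extends to $F$.
\end{proof}

\subsection{Moving the exceptional surface}

Write $v$ for the action of the homotheties on $\cU^*=\cU\setminus F$.

\begin{proposition}\label{prop-tilt}
Suppose that $\CC^*$ acts on $(F,B_F)$. Some power of this action lifts to an action $\zeta$ on $\cU^*$ commuting with $v$. For $M\gg0$ there is a model $Y'=(Y\setminus F)\sqcup F'$ of $g$, of strict toric type, with the following property. The order along $F'$ of a unit on $\cU\setminus B$, and the logarithmic order of a volume form, is a fixed positive multiple of its weight for $v'=Mv+\zeta$.
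\end{proposition}

\begin{proof}
The quotient of $\cU$ by a suitable group of roots of unity is a line bundle on $F$. A power of $g$ is a section of its dual, with divisor supported on $B_F$. So the action lifts to this bundle, and a power of it lifts to $\cU$.

Choose a norm on $\cU$ induced by equivariant projective embeddings of $F$. The derivative of its logarithm along $\zeta$ is bounded. So for $M\gg0$ the logarithm of the norm increases at a rate at least $1$ along the real orbits of $v'$. Thus $v'$ acts properly on $\cU^*$, with compact quotient $F'$. This quotient is algebraic, since $\cU^*$ is covered by finitely many invariant affine sets, each having a unit of positive weight for $v'$.

Add to $\cU^*$ the limits at $0$ of the $v'$-orbits, and glue the result to $Y\setminus F$ along $\cU^*$. Call this $Y'$. The punctured neighborhoods of $F$ and of $F'$ are the same sets, namely those on which the norm is small. Hence $Y'$ is separated and maps properly to $\CC^3$. The assertion about orders holds by construction.

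Near a $\zeta$-fixed point of $F$, choose a chart $\CC^3/G$ in which $v$ and $\zeta$ are diagonal. There, passing from $Y$ to $Y'$ replaces a simplicial cone $\langle e_1,e_2,v\rangle$ by $\langle e_1,e_2,v'\rangle$. This gives a chart $\CC^3/G'$ with $G'$ diagonal and without reflections. As $Y'$ is smooth off its boundary, $G'$ acts freely there, hence faithfully on the boundary coordinates. Translates of these charts cover $F'$, so $Y'$ is of strict toric type.
\end{proof}

\begin{example}
For $g=x_1^2+x_2^2+x_3^2$ we have $Y=\CC^3$, and the origin is a Du Val point. For $g=x_1^a(x_1^2-x_2x_3)^b$ we have $F=\PP^2$, the base $\Gamma$ is a point, and the line $\{x_2=0\}$ is critical. For $g=x_1x_2^2x_3^4$, Proposition \ref{prop-tilt} replaces the blow-up of the origin by a weighted blow-up. Each of these curves is the base of the fibered polynomial $g\cdot(x_4^{d_3}-g)$.
\end{example}

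\section{Theorem \ref{thmD} and Theorem \ref{thmA}}\label{sec-proof}

\subsection{Set-up}

Fix $f$ fibered over a plane curve, and fix $s_0\in\QQ$. Put $x=(x_1,x_2,x_3)$, $x'=(x_4,\dots,x_n)$ and $f^+=f_4\cdots f_n$. After a triangular linear change of coordinates, the distinct roots of $f_k$ in $x_k$ sum to zero for each $k\geq4$.

Let $n_0\leq n$ be maximal such that each of $f_4,\dots,f_{n_0}$ has at least two distinct roots. If $n_0\geq4$, put $u=\Delta_4^{1/\deg\Delta_4}$. If $n_0=3$, put $u=g^{1/d_3}$. In both cases $u$ is a multivalued unit of degree one on $\{g\neq0\}$. For $3\leq j\leq n_0$ define the volume form
\begin{equation}\label{eq-omega}
\omega_j=g^{s_0}\,u^{\,j-3+(d_j-d_3)s_0}\,dx_1\wedge dx_2\wedge dx_3 .
\end{equation}
It is homogeneous of degree $j+d_js_0$.

A \emph{root ratio} is a quotient $(\phi_a-\phi_b)/(\phi_a-\phi_c)$ formed from three distinct roots of $f_4$. On $\{g\neq0\}$ it omits the values $0,1,\infty$. We say that $f_4$ is \emph{balanced} at a point of a model of $g$ if all root ratios are bounded near that point. If $n_0\geq 4$, all differences of roots of $f_4$ are then comparable to $u$. We say that $f_4$ is balanced along a divisor if it is so at a general point of it.

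\subsection{The fibers}

We first show that $f_4$ controls all the higher levels.

\begin{lemma}\label{lem-bounded}
Let $X$ be a normal analytic space, and let $y$ be a holomorphic map from a dense Zariski open subset of $X$ to $\CC^3$. Suppose that the roots of $f_4(y,\cdot)$ are bounded. Then, for every factor $h$ of $f^+$, the coefficients of the polynomial $h(\tau y,x')\in\CC[\tau,x']$ extend holomorphically to $X$.
\end{lemma}

\begin{proof}
Let $\lambda(x)$ be the largest modulus of a root of $f_4$. We show by induction on $k$ that the roots of $f_k$ are bounded by a constant times $\max(\lambda,|x_4|,\dots,|x_{k-1}|)$. Cauchy's estimates and Riemann's extension theorem then give the lemma.

Let $k\geq5$, and fix $x_1,\dots,x_{k-2}$ with $\max(\lambda,|x_4|,\dots,|x_{k-2}|)\leq1$. By induction the roots $\phi_i$ of $f_{k-1}$ satisfy $|\phi_i|\leq K$, for a constant $K\geq1$. By Definition \ref{def-fibered}(ii), the polynomial
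\[
(f_k)_{\red}(wx_1,\dots,wx_{k-2},1,\cdot)
\]
has discriminant equal to a fixed nonzero constant times $\prod(1-w\phi_i)^{e_i}$. So its roots are holomorphic and distinct for $|w|<1/K$. Their values at $w=0$ do not depend on the $x_i$.

By Schottky's theorem, the quotients of their differences are uniformly bounded for $|w|\leq1/2K$. The product of the differences is bounded and the roots sum to zero, so the roots are bounded there. Hence the coefficients of $f_k$ are uniformly bounded on the circle $|x_{k-1}|=2K$, and so inside it. Homogeneity completes the induction.
\end{proof}

\begin{lemma}\label{lem-components}
Let $Y$ be a model of $g$ of toric type, and let $E$ be a boundary component along which $f_4$ is balanced. Up to positive factors, the numbers $\nu+Ns_0$ of the boundary components of $\widehat Y$ over $E$ are exactly the logarithmic orders of $\omega_3,\dots,\omega_{n_0}$ along $E$.
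\end{lemma}

\begin{proof}
Put $r=\ord_Eu$. We claim that the components over $E$ are the valuations for which
\[
x_4/u,\ \dots,\ x_j/u,\ x_{j+1},\ \dots,\ x_n
\]
have residues that are algebraically independent over $\CC(E)$, where $3\leq j\leq n_0$. We use Lemma \ref{lem-step}(c) one level at a time. At level $4$ the claim follows from balancedness. Let $k\geq5$.

If $x_{k-1}$ has generic residue, then $f_{k-1}$ is a unit. So $\Delta_k$ is a unit, and only the unit disc occurs at level $k$.

Suppose instead that $x_4/u,\dots,x_{k-1}/u$ have generic residues. Apply Lemma \ref{lem-bounded} with $y=x/u$. It shows that the roots of $f_k$ have order at least $r$, and that each factor of $f_{k-1}$ has order $r$ times its degree. So $\Delta_k$ has order $r\deg\Delta_k$, and all differences of roots of $f_k$ have order exactly $r$. Besides the unit disc we obtain only the disc of radius $u$ about $0$, and we obtain it when $f_k$ has at least two distinct roots. This proves the claim.

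The $j$th valuation has $(N,\nu)$ proportional to $\big(N_E+(d_j-d_3)r,\ \nu_E+(j-3)r\big)$. Now compare with \eqref{eq-omega}.
\end{proof}

From here through Subsection \ref{sub-critical}, assume that $n_0=n$ and $s_0=-n/d$.

Let $X$ and $y$ be as in Lemma \ref{lem-bounded}, and suppose also that $u(y)$ is bounded away from zero. For $p\in X$, write $f_p^+(\tau,x')$ for the extension of $f^+(\tau y,x')$. The discriminant relations persist at every $p$, with $\Delta_4$ a nonzero constant times a power of $\tau$. So Lemma \ref{lem-step}, applied repeatedly over the line $(\CC_\tau,0)$, constructs the log canonical modification $Z_p$ of $\tau^{d_3}f_p^+$. Over any manifold mapping to $X$, the $Z_p$ form a family that is locally a product, and so do their functorial resolutions.

Let $\delta_k$ be the distance from $x_k$ to the nearest root of $f_k$. By Lemma \ref{lem-step}(b), wedging with $dx_k$ multiplies the norm of a form by $\delta_k$, up to a bounded factor. Put
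\[
\Phi_p=\{f_p^+(1,\cdot)\neq0\}\subset\CC^{n-3},\qquad \sigma_p=f_p^+(1,x')^{s_0}\,dx' .
\]
For $n=3$, the variety $\Phi_p$ is a point and $\sigma_p=1$.

\begin{lemma}\label{lem-fiber}
There is a cycle $c_p$ in $\Phi_p$, along whose ends $|f_p^+|^{s_0}\prod\delta_k\to0$, such that $\int_{c_p}\sigma_p\neq0$.
\end{lemma}

\begin{proof}
Since $n_0=n$, the order of vanishing at the origin is a boundary component $\bar\Phi_p$ of $Z_p$. Its open stratum is $\Phi_p$, with coordinates $x_k/\tau$. By adjunction, $\bar\Phi_p$ is a projective log canonical compactification with ample log canonical divisor. The norm of $\sigma_p$ is comparable to $|f_p^+|^{s_0}\prod\delta_k$. Apply Lemma \ref{lem-vanishing}.
\end{proof}

\subsection{Du Val points give roots}

Let $Y$ be a minimal model as in Section \ref{sec-cones}. The cycle used in the next proof need not be admissible for $f$, so Theorem \ref{thmC} does not apply. We deform the exponent in the fibers instead.

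\begin{proposition}\label{prop-DuVal}
If $Y$ has a Du Val point, then $b_f(-n/d)=0$.
\end{proposition}

\begin{proof}
Let $t:(X,o)\to(\CC,0)$ be the smoothing of a Du Val singularity attached to the point.

\smallskip
\emph{The fibers extend over $o$.} The Milnor fiber of $t$ is simply connected. So after a base change $t\mapsto t^k$, the function $g^{1/d_3}$ and the roots of $f_4$ are single-valued on $X$. Then $g^{1/d_3}$ and the differences of roots are units times powers of $t$.

The Euler vector field $\mathcal E$ lifts to $X$. It preserves $\{t=0\}$ and vanishes at $o$. If $\phi$ is a unit times $t^e$, then $(\mathcal E\phi/\phi)(o)=e\cdot(\mathcal Et/t)(o)$. All our functions have degree one, so they all have the same exponent $e$.

Choose $t$ so that $g^{1/d_3}=t^e$, and put $y=x/t^e$. Then $f_p^+$ is defined for all $p\in X$. For $t(p)\neq0$ we have
\[
g(y(p))=1,\qquad f(\tau y(p),x')=\tau^{d_3}f_p^+(\tau,x').
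\]

\smallskip
\emph{Integration along the fibers.} Take the cycle $c_o$ of Lemma \ref{lem-fiber}, placed in the hyperplane $\{\tau=1\}$. Intersect the complex cone over it with the unit sphere of $\CC^{n-2}$. This gives a cycle for the form $\tau^2(\tau^{d_3}f_o^+)^{s_0}d\tau\wedge dx'$, with period $\pm2\pi i\int_{c_o}\sigma_o\neq0$. The cycle is admissible, because the norm $|\tau|^{3+d_3s_0}|f_o^+|^{s_0}\prod\delta_k$ is homogeneous of degree $0$.

Apply Proposition \ref{prop-deform} with $\chi=1+a_0\tau^{d_3}+\sum_{k\geq4}a_kx_k^{d_3}$, and let $c_s$ be the compact representative. Shrink $X$ so that $f_p^+/f_o^+$ is close to $1$ on the support of $c_s$. For a monomial $q$ in $(\tau,x')$, the function
\[
J_q(p,s)=\int_{c_s}q\,\tau^2(\tau^{d_3}f_p^+)^s\,d\tau\wedge dx'
\]
is holomorphic in $p\in X$ and meromorphic in $s$.

We claim that $J_q$ is holomorphic at $s_0$, and that it vanishes there if $\deg q>0$. It suffices to check this on germs of discs through $o$. Over such a disc, the resolutions of the $Z_p$ form a smooth family. Near the relevant compact sets, their boundaries together with $H$ have relative normal crossings. Transport the chains and homologies of Proposition \ref{prop-deform} in this family. The transported compact chain is homologous to $c_s$ relative to $H$. So the conclusion of that proposition holds at nearby $p$, for the transported admissible cycle. The claim now follows from Remark \ref{rmk-adm}(c).

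Put $\rho(p)=J_1(p,s_0)$. It is holomorphic on $X$, and $\rho(o)\neq0$.

\smallskip
\emph{Integration along the base.} On each Milnor fiber, let $\Omega$ be the pull-back under $y$ of the contraction of $dx_1\wedge dx_2\wedge dx_3$ with $\mathcal E$. Up to a factor depending only on $t$, both $\Omega$ and $\rho\,\Omega$ generate the relative dualizing sheaf of $t$.

Any such generator has a nonzero period on the fibers near $o$. Indeed, for the weighted homogeneous residue form on the semi-universal deformation of a Du Val singularity, the periods vanish simultaneously only over the origin \cite{Loo}. Any other generator is a unit times this form. By weighted homogeneity, the part of the unit that vanishes at the singular point contributes periods of smaller order.

So there is a compact $2$-cycle $\gamma$ in a Milnor fiber with $\int_\gamma\rho\,\Omega\neq0$. Map $\gamma\times c_s$ to $\{f\neq0\}$ by $(p,\tau,x')\mapsto(\tau y(p),x')$. The standard volume form pulls back to $\pm\tau^2\,\Omega\wedge d\tau\wedge dx'$. The image is a compact chain, whose boundary lies in the zero set of the polynomial $1+a_0g+\sum a_kx_k^{d_3}$. This polynomial pulls back to $\chi$. Hence \eqref{eq-parts} holds for this chain and this polynomial. Letting $s\to s_0$ and using the claim, we obtain
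\[
b_f(s_0)\int_\gamma\rho\,\Omega=0. \qedhere
\]
\end{proof}

\subsection{The exceptional surface gives roots}\label{sub-critical}

Now suppose that we are in the situation of Subsection \ref{sub-surface}. Whenever $\omega_j$ has degree $0$, its contraction with the Euler field descends to a volume form $\bar\omega_j$ on $F^\circ$.

\begin{lemma}\label{lem-balanced}
If $\dim\Gamma\leq1$, then $f_4$ is balanced at every point of every fiber of $\psi$ that meets $F^\circ$.
\end{lemma}

\begin{proof}
A root ratio is a morphism $r$ from a finite \'etale cover of $F^\circ$ to $\PP^1\setminus\{0,1,\infty\}$.

If $\Gamma$ is a point, the cover has logarithmic Kodaira dimension $0$. So its quasi-Albanese map is dominant \cite{Ka81}, and units that are multiplicatively independent modulo constants are algebraically independent. Applied to $r$ and $1-r$, this shows that $r$ is constant.

If $\Gamma$ is a curve, then $r$ is constant on the general fibers, which are copies of $\CC^*$. So $r$ is an algebraic function on $\Gamma$, and it is bounded near every point of $\psi(F^\circ)$.
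\end{proof}

\begin{proposition}\label{prop-critical}
We have $b_f(-n/d)=0$ in each of the following cases:
\begin{enumerate}[label=(\alph*)]
\item $\dim\Gamma=2$;
\item $\dim\Gamma\leq1$, the form $\bar\omega_n$ has nonzero logarithmic order along every active component, and there is a critical curve.
\end{enumerate}
\end{proposition}

\begin{proof}
The log canonical divisor of $\widehat Y$ is nef over $\CC^n$. So $\widehat Y$ maps crepantly onto the log canonical modification of $f$.

(a) Consider the component over $F$ with $(N,\nu)=(d,n)$. Take a curve through a general point of it on which the log canonical divisor has degree zero. Since $K_F+B_F$ is big, this curve maps to a point of $F$. By Lemma \ref{lem-step}(b) it then maps to a point at each successive level, which is absurd. So the component is not contracted, and Theorem \ref{thm-BSZ} applies.

(b) We construct an admissible cycle with nonzero period, and apply Theorem \ref{thmC}.

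\smallskip
\emph{A cycle in the base.} Let $\Lambda$ be a critical curve. Take a toric cover of a neighborhood of its corner by a bidisc with coordinates $(a,b)$, on which $y=x/u$ is single-valued. There
\[
\bar\omega_n=\varepsilon(a,b)\,a^{\alpha}b^{\beta}\,d\log a\wedge d\log b,
\]
where $\varepsilon$ is a unit and $\alpha\beta\neq0$. Parametrize a lift of $\Lambda$ by $z\mapsto(a(z),b(z))$, with orders $k,l>0$ at $z=0$.

Divide $\bar\omega_n$ by a root of a generator of a multiple of $K_F+B_F$ along the fiber. The quotient is a power of an algebraic unit on $\Lambda\cap F^\circ\cong\CC$, so it is constant there. Hence $k\alpha+l\beta=0$, and we may assume that $\alpha>0$. Consider the cylinder
\[
\Sigma=\{(ra(z),b(z)):\ |z|=\epsilon,\ 0<r\leq1\}.
\]
Its boundary circle lies on $\Lambda\cap F^\circ$, where it bounds a disc. The cylinder and the disc form a cycle $\gamma$ in $F^\circ$. At its only end, $\|\bar\omega_n\|\to0$.

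\smallskip
\emph{Adding the fibers.} By Lemmas \ref{lem-balanced} and \ref{lem-bounded}, $f_p^+$ is defined for all $p$ in the bidisc. It is constant along $\Lambda$, since its coefficients are bounded functions on $\CC$. Take the cycle of Lemma \ref{lem-fiber} at the center, and transport it over the bidisc. The branch of $\Lambda$ is contractible, so we may choose the transport to be the identity over it. Then $\rho(p)=\int_{c_p}\sigma_p$ is holomorphic on the bidisc, and $\rho(0)\neq0$. Over the disc in $\Lambda$ we use the constant family of cycles.

In the coordinates $x'=uy'$ we have
\[
f^{s_0}\,dx_1\wedge\dots\wedge dx_n=\omega_n\wedge\sigma_p(y').
\]
The family $(c_p)_{p\in\gamma}$ is a cycle in $\PP^{n-1}\setminus\{f=0\}$, which we may take subanalytic. Let $c$ be the circle bundle over it defined by $\max(\|x\|_{\cU},|x'|)=1$, where $\|\cdot\|_{\cU}$ is a norm on $\cU$ that is homogeneous of degree one.

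The cycle $c$ is relatively compact in $\cU\times\CC^{n-3}$. On such a set the norm of the displayed form, computed on $\widehat Y$, is comparable to $\|\bar\omega_n\|\cdot\|\sigma_p\|$. Both factors are bounded on $c$, and at each end of $c$ one of them tends to zero. So $c$ is admissible.

\smallskip
\emph{The period.} The integral over $c$ equals $\pm2\pi i\int_\gamma\rho\,\bar\omega_n$. The disc lies in a complex curve and contributes nothing. As $\epsilon\to0$, the integral over $\Sigma$ tends to
\[
\pm\frac{2\pi i\,l}{\alpha}\,\rho(0)\,\varepsilon(0)\,\lim_{z\to0}a(z)^\alpha b(z)^\beta\neq0. \qedhere
\]
\end{proof}

\subsection{Theorem \ref{thmD}}

We now drop the assumptions $n_0=n$ and $s_0=-n/d$.

\begin{proof}[Proof of Theorem \ref{thmD}]
Choose $S$ by Lemma \ref{lem-S}, and put
\[
\mathcal J=\{\,j:\ 3\leq j\leq n_0,\ j+d_js_0=0\,\}.
\]
Root ratios have degree $0$, so $f_4$ is balanced along $F\subset Y_S$. If $\mathcal J$ is empty, Lemma \ref{lem-components} shows that $\widehat Y_S$ is the desired model.

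Assume that $\mathcal J\neq\emptyset$, and pick $j\in\mathcal J$. There is a point with $x_1=\dots=x_j=0$ at which $f_{j+1}\cdots f_n$ does not vanish. So the Bernstein--Sato polynomial of $f_{\leq j}=f_3\cdots f_j$ divides $b_f(s)$, and $s_0=-j/d_j$ is not one of its roots. Propositions \ref{prop-DuVal} and \ref{prop-critical} apply to $f_{\leq j}$.

Let $Y$ be the minimal model obtained from $Y_S$. By Proposition \ref{prop-DuVal} it has no Du Val point. So it is of strict toric type, by Proposition \ref{prop-local}. The boundary components of $\widehat Y$ that do not lie over $F$ are components of $\widehat Y_S$, and they satisfy $\nu+Ns_0\neq0$. If $F$ has been contracted, then $\widehat Y$ is the desired model.

Suppose that $F$ has not been contracted. Proposition \ref{prop-critical}(a) gives $\dim\Gamma\leq1$. An active component of $B_F$ lies on a component $E\neq F$ of $B$, and $f_4$ is balanced along $E$ by Lemma \ref{lem-balanced}. By Lemma \ref{lem-components}, every $\omega_i$ has nonzero logarithmic order along $E$. Thus, for all $i\in\mathcal J$, the form $\bar\omega_i$ has nonzero logarithmic order along every active component. By Proposition \ref{prop-critical}(b), there is no critical curve.

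Proposition \ref{prop-action} now gives a $\CC^*$-action on $(F,B_F)$ for which every $\bar\omega_i$ with $i\in\mathcal J$ has nonzero weight. Take $\zeta$ and $Y'$ from Proposition \ref{prop-tilt}, and let $w_i$ be the weight of $\omega_i$ for $\zeta$. The logarithmic order of $\omega_i$ along $F'$ is a positive multiple of
\[
M(i+d_is_0)+w_i .
\]
For $i\in\mathcal J$ this is $w_i\neq0$. For the other $i$ it is nonzero once $M$ is large.

Root ratios are constant on the $v'$-orbits, because they omit three values. So $f_4$ is balanced along $F'$. By Lemma \ref{lem-components}, the model of $f$ built over $Y'$ has the required property.
\end{proof}

\subsection{Theorem \ref{thmA}}

\begin{proof}[Proof of Theorem \ref{thmA}]
All poles are rational. Let $s_0\in\QQ$ with $b_f(s_0)\neq0$. By Theorem \ref{thmD} and Proposition \ref{propB}, the number $s_0$ is a pole of neither $Z_f^{\mot}(s)$ nor $Z_{f,0}^{\mot}(s)$. Since $b_{f,0}(s)=b_f(s)$, both versions of the conjecture follow.
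\end{proof}

\begin{remark}\label{rmk-limit}
We have not compared orders of poles with multiplicities of roots. Nor can we omit the discriminants when $n\geq4$. For an arbitrary form in four variables, the Du Val points of Proposition \ref{prop-local} are replaced by smoothings of canonical Gorenstein threefold singularities. We know no analogue for these of the theorem on periods used in Proposition \ref{prop-DuVal}.
\end{remark}

\end{document}
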